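\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\M}{\mathsf M}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Uniqueness and decay of correlations in two-dimensional\\ random field models with frustration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an arbitrarily weak random field forces uniqueness of the Gibbs state, with polynomial decay of the boundary influence, in two families of Ising systems on $\Z^2$ that violate the FKG lattice condition. The first is an open set of finite-range Hamiltonians containing the ferromagnets at all positive temperatures, in any bounded random field. The second consists of Kac models with a competing short-range interaction, in any random field, Gaussian included. In both cases the amount of frustration allowed does not shrink as the disorder tends to zero.
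\end{abstract}

\section{Introduction}

Write $|x|$ for the $\ell_1$-norm on $\Z^2$, $d(\cdot,\cdot)$ for the corresponding distance, and $x\sim y$ when $|x-y|=1$. Let $\Lambda_N=[-N,N]^2\cap\Z^2$. A \emph{box} is a translate of some $\Lambda_N$. The random field $\{h_x:x\in\Z^2\}$ is i.i.d.\ and not almost surely constant, and $\P,\E$ refer to its law. For a box $\Lambda$ and a configuration $\tau$ outside it, define
\begin{equation}\label{eq-model}
\mu^\tau_\Lambda(\sigma)\propto\exp\Big\{\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{x-y}\sigma_x\sigma_y+\sum_{A\cap\Lambda\neq\emptyset}V_A\sigma_A+\sum_{x\in\Lambda}h_x\sigma_x\Big\},\qquad\sigma\in\{-1,1\}^\Lambda .
\end{equation}
Here $\sigma=\tau$ outside $\Lambda$, $\sigma_A=\prod_{x\in A}\sigma_x$, and the temperature is absorbed in the coefficients. The interaction $V$ is translation invariant and vanishes on sets of diameter larger than $R$. It is subject to no sign or symmetry condition, and we put $\|V\|=\sum_{A\ni o}|V_A|$, where $o$ is the origin. We consider two settings.

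\begin{itemize}
\item[(A)] \emph{Finite range.} $J_x=J_{-x}\ge0$ has finite support and is positive when $|x|=1$. The field is bounded: $|h_x|\le M$.
\item[(B)] \emph{Kac interaction.} $J=\beta\,q*q$, where $\beta>0$ and $q$ is the probability distribution on $\Z^2$ proportional to $e^{-\gamma|x|}$, with $0<\gamma\le1$. The law of the field is unrestricted.
\end{itemize}

For $B\subset\Lambda_N$, let $\Delta_N(B)$ be the supremum over $\tau,\tau'$ of the total variation distance between the laws of $(\sigma_x)_{x\in B}$ under $\mu^\tau_{\Lambda_N}$ and $\mu^{\tau'}_{\Lambda_N}$. The supremum is taken after the field has been sampled.

\begin{theorem}\label{thm-main}
There is $\lambda>0$, depending only on $(J,R,M)$ in setting (A) and only on $R$ in setting (B), such that the following holds. If $\|V\|\le\lambda$, then for every non-degenerate law of the field allowed in that setting there are $C,\alpha>0$ with
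$$\E\,\Delta_N(B)\le C|B|N^{-\alpha}\qquad\text{for all }N\ge1\text{ and }B\subset\Lambda_{N/2}.$$
In particular, the Gibbs state is almost surely unique.
\end{theorem}

The essential point is the order of the quantifiers: $\lambda$ is chosen before the law of the field. Setting (A) includes the $J_1$--$J_2$ model and the ANNNI model with a weak antiferromagnetic coupling, as well as all weak multi-spin interactions. In setting (B) the couplings $J_x$ are $O(\beta\gamma^2)$. For small $\gamma$, therefore, $V$ can exceed them by an arbitrarily large factor, and the net nearest-neighbor coupling can be antiferromagnetic. This is a van der Waals model in the sense of Lebowitz and Penrose \cite{LP66}, with the random field playing the role of a random chemical potential.

Imry and Ma \cite{IM75} predicted that any amount of disorder removes phase coexistence in two dimensions. Aizenman and Wehr \cite{AW90} proved, for very general systems, that the \emph{spatial average} of the observable coupled to the field is the same in all Gibbs states. To pass from this to uniqueness they used monotonicity. For the ferromagnetic random field Ising model, the decay of the boundary influence was later quantified by Chatterjee \cite{C18}. It was shown to be at least polynomial by Aizenman and Peled \cite{AP19}, and exponential by Ding and Xia \cite{DX21} and by Aizenman, Harel and Peled \cite{AHP20}. All of these arguments rest on the FKG inequality.

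Without monotonicity, the strongest general estimates that we know of are those of Dario, Harel and Peled \cite{DHP24}, which again concern spatial averages. Those authors conjectured that, for Gaussian disorder, the boundary influence also vanishes at each single site \cite[Conjecture 2.1]{DHP24}. Theorem~\ref{thm-main} confirms this, with a polynomial rate, in setting (B). It proves the analogous statement for bounded disorder in setting (A). To our knowledge, pointwise uniqueness at arbitrarily weak disorder was not previously known for a frustrated short-range system whose pure version has coexisting phases.

The theorem does not follow by perturbing the results of \cite{DX21,AHP20}. Exponential decay is typically stable under small non-monotone perturbations; see \cite{CD18} for a result of this kind. But the permitted perturbation is controlled by the correlation length. At low temperature and disorder strength $\epsilon$, this length is at least $e^{c\epsilon^{-4/3}}$ \cite{DW23,DZ24}. That route therefore gives a threshold which vanishes with $\epsilon$, whereas ours stays fixed.

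We also record what is not achieved. Our rate is polynomial. We expect exponential decay, but the proofs in \cite{DX21,AHP20} use planarity and monotonicity under arbitrary conditioning, and our models have neither. The threshold in (A) is not uniform as the temperature tends to zero or as $M\to\infty$. The random field Potts model is not covered.

The proof has two parts. In Section~\ref{sec-corr} we show that, although the lattice condition fails, every increasing function is positively correlated with every sufficiently regular increasing function. This holds uniformly in the external field and at every temperature, including in the coexistence region. In Section~\ref{sec-decay} we construct extremal boundary conditions from this inequality and prove Theorem~\ref{thm-main}. The final multi-scale step there follows the scheme of \cite{AP19}.

\section{A correlation inequality for frustrated systems}\label{sec-corr}

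\subsection{Outline of the proof}

Fix a box $\Lambda$. For $F:\{-1,1\}^\Lambda\to\mathbb R$, define
$$\partial_xF=\tfrac12\big(F|_{\sigma_x=1}-F|_{\sigma_x=-1}\big),\qquad \M_xF=\tfrac12\big(F|_{\sigma_x=1}+F|_{\sigma_x=-1}\big).$$
Then $\partial_x(FG)=\partial_xF\,\M_xG+\M_xF\,\partial_xG$. Let $\|F\|$ be the supremum norm, and put
$$[F]=\sum_x\|\partial_xF\|,\qquad |F|_*=\|F\|+[F].$$
We will use that $\max F-\min F\le2[F]$, that $|FG|_*\le|F|_*|G|_*$, and that $\M_x$ increases neither $\|\cdot\|$ nor $[\cdot]$. Throughout, $\theta=1/100$.

\begin{definition}\label{def-regular}
A function $f$ is \emph{regular with weight} $w:\Lambda\to[0,\infty)$ if
$$|\partial_xf-w_x|_*\le\theta w_x\qquad\text{for all }x\in\Lambda.$$
In setting (B) we require in addition that $0<w_x\le e^{|x-y|}w_y$ for all $x,y\in\Lambda$.
\end{definition}

Regular functions are increasing. Now fix a number $M'$. A probability measure on $\{-1,1\}^\Lambda$ is called \emph{admissible} if it has the form
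\begin{equation}\label{eq-admissible}
\nu(\sigma)\propto\exp\Big\{\sum_{\{x,y\}\subset\Lambda}J_{x-y}\sigma_x\sigma_y+W(\sigma)+\sum_{x\in\Lambda}k_x\sigma_x\Big\},\qquad W=\sum_{A\subset\Lambda}W_A\sigma_A,
\end{equation}
subject to the following conditions. The coefficients $W_A$ vanish on sets of diameter larger than $R$, and $\sum_{A\ni x}|W_A|\le\lambda$ for all $x$. In setting (A), $|k_x|\le M'$ for all $x$; in setting (B), $k$ is arbitrary. No translation invariance is assumed. The exponents allowed in \eqref{eq-admissible} form a convex set.

\begin{prop}\label{prop-corr}
There is $\lambda\in(0,1]$, depending only on $(J,R,M')$ in setting (A) and only on $R$ in setting (B), such that
$$\Cov_\nu(u,f)\ge0$$
for every box, every admissible $\nu$, every increasing $u$ and every regular $f$.
\end{prop}

We write $\preceq$ for stochastic domination. The proposition is used only through the following consequence.

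\begin{cor}\label{cor-compare}
If $\nu,\nu'$ are admissible and the exponent of $\nu'$ exceeds that of $\nu$ by a regular function $f$, then $\nu\preceq\nu'$.
\end{cor}
\begin{proof}
The measures $\nu_s\propto e^{sf}\nu$, $0\le s\le1$, are admissible. For increasing $u$ we have $\frac{d}{ds}\nu_s(u)=\Cov_{\nu_s}(u,f)\ge0$.
\end{proof}

Proposition~\ref{prop-corr} is proved in two steps.
\begin{itemize}
\item In Section~\ref{sec-weak} we treat weak ferromagnetic coupling, using a discrete form of the Helffer--Sj\"ostrand representation \cite{HS94}. In setting (A), a Harnack-type inequality lets each frustrated term be dominated by a nearest-neighbor path. There is a similar mechanism in the theory of inverse-positive matrices \cite{L77}.
\item In Section~\ref{sec-strong} we transfer the rest of the ferromagnetic interaction to auxiliary variables, by edge decoration \cite{F59} or by the Hubbard--Stratonovich transformation. Given these variables, the spins are weakly coupled, as in the decomposition used in \cite{BB19}. The first step then shows that the auxiliary variables satisfy the FKG lattice condition exactly.
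\end{itemize}

\subsection{Weak coupling}\label{sec-weak}

We begin with a calculation. Suppose that for each $z$ we are given a function $t_z$ with values in $[-1,1]$ which does not depend on $\sigma_z$. Set
$$\mathcal LF=\sum_z(\sigma_z-t_z)\,\partial_zF .$$
The $z$-th term is $F$ minus an average of the two values $F|_{\sigma_z=\pm1}$. Hence $\mathcal LF\le0$ at a minimum of $F$ and $\mathcal LF\ge0$ at a maximum. So for $a>0$ the operator $a+\mathcal L$ is invertible, and
\begin{equation}\label{eq-max}
(a+\mathcal L)D=F\quad\Longrightarrow\quad\min F\le aD\le\max F .
\end{equation}
The product rule gives
\begin{equation}\label{eq-commute}
\partial_x\mathcal LF=(1+\mathcal L_x)\partial_xF-\sum_{z\ne x}(\partial_xt_z)\,\M_x\partial_zF,\qquad\text{where }\ \mathcal L_x=\sum_{z\ne x}(\sigma_z-\M_xt_z)\partial_z .
\end{equation}
The operator $\mathcal L_x$ acts on functions of $(\sigma_z)_{z\neq x}$ and has the same form as $\mathcal L$. Thus \eqref{eq-max} and \eqref{eq-commute} apply to it as well.

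Suppose also that $\sum_v\|\partial_vt_z\|\le1/2$ for all $z$. If $(1+\mathcal L_x)D=F$, then applying $\partial_v$ and using \eqref{eq-commute} and \eqref{eq-max} with $a=2$ gives
$$2\|\partial_vD\|\le\|\partial_vF\|+\sum_z\|\partial_vt_z\|\,\|\partial_zD\| .$$
Summing over $v$, we obtain
\begin{equation}\label{eq-lip}
(1+\mathcal L_x)D=F\quad\Longrightarrow\quad[D]\le\tfrac23[F].
\end{equation}

\begin{lemma}\label{lem-weak}
Let $\nu\propto e^U$, where $U=b\sum_{x\sim y}\sigma_x\sigma_y+W+\sum_xk_x\sigma_x$, the first sum is over the edges of $\Lambda$, and $W$ is as in \eqref{eq-admissible}. Then $\Cov_\nu(u,f)\ge0$ for all increasing $u$ and regular $f$ in each of the following cases.
\begin{itemize}
\item[(A)] $0<b\le b_0$ for an absolute constant $b_0$, $\max_x|k_x|\le M''$, and $\lambda$ is small in terms of $(b,R,M'')$.
\item[(B)] $b=0$, $k$ is arbitrary, and $\lambda$ is small in terms of $R$.
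\end{itemize}
In each case, regularity is understood as in the setting of the same name.
\end{lemma}

\begin{proof}
Take $t_z=\tanh(\partial_zU)$, the conditional mean of $\sigma_z$ given the other spins. Then
$$\nu(u\,\mathcal L\Psi)=\sum_x\nu\big((1-t_x^2)\,\partial_xu\,\partial_x\Psi\big).$$
In particular, $\mathcal L$ is self-adjoint in $L^2(\nu)$ and its kernel consists of the constants. So there is $\Psi$ with $\mathcal L\Psi=f-\nu(f)$. With $D_x=\partial_x\Psi$,
$$\Cov_\nu(u,f)=\sum_x\nu\big((1-t_x^2)\,\partial_xu\;D_x\big).$$
It therefore suffices to show that $D_x\ge0$ pointwise. Put $a_{xz}=\partial_xt_z$. By \eqref{eq-commute},
\begin{equation}\label{eq-system}
(1+\mathcal L_x)D_x=\partial_xf+\sum_{z\neq x}a_{xz}\,\M_xD_z .
\end{equation}
Let $w$ be the weight of $f$. Below, $C_R$ denotes constants depending only on $R$.

\medskip\noindent{\bf Case (B).} We have $\|a_{xz}\|\le\|\partial_x\partial_zW\|\le\lambda\1_{|x-z|\le R}$. For small $\lambda$ this gives $\sum_z\|a_{xz}\|w_z\le\theta w_x$. Let $\rho=\max_x\|D_x\|/w_x$. By \eqref{eq-system} and \eqref{eq-max}, $\rho\le1+\theta+\theta\rho$, so $\rho\le2$. A second application of \eqref{eq-max} yields $D_x\ge(1-\theta)w_x-2\theta w_x>0$.

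\medskip\noindent{\bf Case (A).} We may assume that $w>0$ everywhere: add $\delta\sum_x\sigma_x$ to $f$, and let $\delta\to0$ at the end.

{\bf Step 1: the coefficients.} Let $y_z=\partial_zU-k_z$ and $s_z=\cosh^{-2}k_z$. For small $\lambda$ we have $|y_z|_*\le9b$. The function
$$y\mapsto\frac{\tanh(k_z+y)-\tanh k_z}{s_z}=\frac{\tanh y}{1+\tanh k_z\tanh y}$$
is analytic and bounded on the complex disc $|y|\le1/2$, uniformly in $k_z$, and its derivative at $0$ is $1$. We expand it in a power series and use $|\partial_x(y_z^n)|_*\le n|y_z|_*^{n-1}|\partial_xy_z|_*$. For small $b_0$ this gives
$$|a_{xz}-s_z\partial_xy_z|_*\le C\,b\,s_z\,|\partial_xy_z|_*$$
with an absolute constant $C$. Since $\partial_xy_z=b\1_{x\sim z}+\partial_x\partial_zW$, we may write
\begin{equation}\label{eq-coeff}
a_{xz}=c_{xz}+e_{xz},\qquad c_{xz}=b\,s_z\1_{x\sim z},\qquad|e_{xz}|_*\le C\,b\,c_{xz}+C_R\lambda\1_{|x-z|\le R}.
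\end{equation}
The $c_{xz}$ do not depend on $\sigma$, and $c_{xz}\ge c_*:=b\cosh^{-2}M''$ when $x\sim z$. For small $b_0$ and $\lambda$, all row and column sums of the matrix $(c_{xz}+\|e_{xz}\|)$ are at most $1/2$. In particular, \eqref{eq-lip} holds.

{\bf Step 2: an interpolation.} For $0\le s\le1$, consider the following linear system for functions $D_x$ of $(\sigma_z)_{z\ne x}$:
\begin{equation}\label{eq-interp}
(1+\mathcal L_x)D_x=F_x:=w_x+\sum_zc_{xz}\M_xD_z+s\Big(\partial_xf-w_x+\sum_{z\neq x}e_{xz}\M_xD_z\Big).
\end{equation}
By \eqref{eq-max} and the bound on row sums, the associated fixed point map is a contraction in the supremum norm. So the solution is unique and depends continuously on $s$. For $s=1$, the system is \eqref{eq-system}.

Let $g_x=\min D_x$. We claim that, for every $s$,
\begin{equation}\label{eq-cone}
g_x\ge\tfrac12w_x,\qquad g_x\ge\tfrac12c_{xz}g_z,\qquad[D_x]\le\tfrac1{10}g_x\qquad\text{for all }x\text{ and all }z\sim x .
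\end{equation}
For $s=0$, the solution is the vector of constants $g=\sum_{n\ge0}c^nw$, where $c=(c_{xz})$, and it satisfies \eqref{eq-cone}. The set of $s$ for which \eqref{eq-cone} holds is closed. So it suffices to show that \eqref{eq-cone} implies the same inequalities in strict form.

{\bf Step 3: self-improvement.} Assume \eqref{eq-cone}, and set $S_x=\sum_zc_{xz}g_z$. The third inequality gives
$$|\M_xD_z|_*\le g_z+3[D_z]\le2g_z .$$
If $1\le|x-z|\le R$, then $x$ and $z$ are joined by a nearest-neighbor path of length at most $R$ inside the box $\Lambda$. Applying the second inequality along this path, we get
$$g_z\le(2/c_*)^R\,S_x .$$
Together with \eqref{eq-coeff}, this gives
$$\Big|\sum_{z\neq x}e_{xz}\M_xD_z\Big|_*\le\big(2Cb+C_R\lambda(2/c_*)^R\big)S_x\le\theta S_x,$$
provided that we first take $b_0$ small and then $\lambda$ small in terms of $(b,R,M'')$. Since $f$ is regular, it follows that
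$$\min F_x\ge(1-\theta)(w_x+S_x),\qquad[F_x]\le\tfrac1{10}S_x+\theta(w_x+S_x)\le0.11\,(w_x+S_x).$$
By \eqref{eq-max} and \eqref{eq-lip}, $g_x\ge0.99\,(w_x+S_x)$ and $[D_x]\le0.08\,g_x$. All three inequalities in \eqref{eq-cone} are therefore strict. This proves the claim, and the case $s=1$ gives $D_x>0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-corr}}\label{sec-strong}

We represent $\nu$ as the $\sigma$-marginal of a measure proportional to
\begin{equation}\label{eq-joint}
\exp\Big\{U(\sigma)+\sum_{i\in I}\phi_i\,\ell_i(\sigma)\Big\}\prod_{i\in I}\rho(d\phi_i).
\end{equation}
Here $I$ is finite, $\rho$ is a probability measure on $\mathbb R$, each $\ell_i$ is a regular linear function, and $U$ is as in Lemma~\ref{lem-weak}.

In setting (A), let $b=\min(b_0,\min_{|x|=1}J_x)$. Let $I$ be the set of pairs $\{x,y\}\subset\Lambda$ with $J'_{xy}:=J_{x-y}-b\1_{x\sim y}>0$. Take $\rho$ uniform on $\{-1,1\}$, and
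$$\ell_{\{x,y\}}=L_{xy}(\sigma_x+\sigma_y),\qquad\text{where }L_{xy}>0\text{ and }\cosh 2L_{xy}=e^{2J'_{xy}}.$$
Then $\cosh\ell_{\{x,y\}}$ is a constant multiple of $e^{J'_{xy}\sigma_x\sigma_y}$, which gives \eqref{eq-joint}. For $\phi\in[-1,1]^I$, the total field in \eqref{eq-joint} is bounded by a constant $M''$ depending only on $J$ and $M'$.

In setting (B), let $b=0$ and $I=\Lambda_n$, and let $\rho$ be the standard Gaussian law. Put
$$\ell_z=\sqrt\beta\sum_{x\in\Lambda}q(x-z)\sigma_x,$$
which is regular because $\gamma\le1$. Integrating out $\phi$ produces the pair couplings $\beta\sum_{z\in\Lambda_n}q(x-z)q(y-z)$. These tend to $J_{x-y}$ as $n\to\infty$. Since $\Lambda$ is fixed, it is enough to prove the inequality for each $n$.

Let $\nu_\phi$ be the measure on spins proportional to $\exp\{U+\sum_i\phi_i\ell_i\}$, and let $Z(\phi)$ be its normalizing constant. We allow $\phi\in[-1,1]^I$ in setting (A) and $\phi\in\mathbb R^I$ in setting (B). Lemma~\ref{lem-weak} applies to every $\nu_\phi$. Hence
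$$\frac{\partial^2\log Z}{\partial\phi_i\partial\phi_j}=\Cov_{\nu_\phi}(\ell_i,\ell_j)\ge0,\qquad\frac{\partial}{\partial\phi_i}\nu_\phi(u)=\Cov_{\nu_\phi}(u,\ell_i)\ge0\quad\text{for increasing }u .$$
The law of $\phi$ has density proportional to $Z$ with respect to a product measure, and the first inequality says that this density is log-supermodular. By the FKG inequality \cite{FKG71,KR80}, increasing functions of $\phi$ are positively correlated. The second inequality says that $\nu_\phi(u)$ and $\nu_\phi(f)$ are increasing in $\phi$. So in
$$\Cov_\nu(u,f)=\mathbf E_\phi\big[\Cov_{\nu_\phi}(u,f)\big]+\mathbf{Cov}_\phi\big(\nu_\phi(u),\nu_\phi(f)\big),$$
where $\mathbf E_\phi$ and $\mathbf{Cov}_\phi$ refer to the law of $\phi$, the second term is nonnegative. The first is nonnegative by Lemma~\ref{lem-weak}. \qed

\section{Decay of the boundary influence}\label{sec-decay}

\subsection{Outline of the proof}

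The all-plus boundary condition need not be maximal in a frustrated model. In Section~\ref{sec-extremal} we replace it by an external field that decays exponentially away from the boundary. This gives two measures $\mu^\pm_\Lambda$ which bound all the others, and a nonnegative gap between their magnetizations.

In Section~\ref{sec-perturb} we perturb the field in the middle of a box. The resulting change in the free energy difference between $\mu^+_\Lambda$ and $\mu^-_\Lambda$ is bounded by the gap near a surrounding contour. In two dimensions, this forces the total gap in the middle of the box to be well below its mean with probability bounded away from zero.

In Section~\ref{sec-final} we show that this is impossible if the mean gap decays more slowly than every power.

To treat both settings at once, put $\gamma=1$ in setting (A).

\subsection{Extremal boundary conditions}\label{sec-extremal}

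For a box $\Lambda$, let
$$w^\Lambda_x=Ke^{-\gamma\,d(x,\Lambda^c)/2},\qquad x\in\Lambda .$$
We choose $K=K(J,R)$ so large that the following holds whenever $\|V\|\le1$. Let $H$ be the sum of any collection of $J$- and $V$-terms of \eqref{eq-model} that meet both $\Lambda$ and $\Lambda^c$, with the spins outside $\Lambda$ fixed arbitrarily. Then
\begin{equation}\label{eq-K}
|\partial_xH|_*\le\tfrac\theta2\,w^\Lambda_x\qquad\text{for all }x\in\Lambda .
\end{equation}
This is possible because $V$ has finite range and $J_x\le C(1+|x|)^2e^{-\gamma|x|}$.

In setting (A), set $M'=201M+K$. In both settings, let $\lambda$ be given by Proposition~\ref{prop-corr}, and assume $\|V\|\le\lambda$. This choice does not depend on the law of the field. From now on the constants $c,C$ may depend on all parameters of the model, including that law.

Let $\mu_\Lambda[k]$ be the measure obtained from \eqref{eq-model} by keeping only the terms contained in $\Lambda$ and replacing $h$ by $h+k$. Define
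$$\mu^\pm_\Lambda=\mu_\Lambda[\pm w^\Lambda].$$
These measures depend only on $(h_x)_{x\in\Lambda}$.

\begin{lemma}\label{lem-sandwich}
Let $\Lambda'\subset\Lambda$ be boxes. Let $\nu$ be either $\mu^\tau_\Lambda$ for some $\tau$, or $\mu_\Lambda[k]$ for some $k$ with $|k_x|\le\frac\theta2w^{\Lambda'}_x$ on $\Lambda'$. Then the marginal $\nu'$ of $\nu$ on $\Lambda'$ satisfies $\mu^-_{\Lambda'}\preceq\nu'\preceq\mu^+_{\Lambda'}$.
\end{lemma}
\begin{proof}
Condition on the spins in $\Lambda\setminus\Lambda'$. The resulting measure is admissible on $\Lambda'$, and so are $\mu^\pm_{\Lambda'}$. By \eqref{eq-K}, the exponent of $\mu^+_{\Lambda'}$ exceeds that of the conditional measure by a function which is regular with weight $w^{\Lambda'}$. Corollary~\ref{cor-compare} gives the upper bound after averaging over the conditioning. The lower bound is proved in the same way.
\end{proof}

Define the gaps
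$$m^\Lambda(x)=\tfrac12\big(\mu^+_\Lambda(\sigma_x)-\mu^-_\Lambda(\sigma_x)\big)\in[0,1],\qquad m_\ell(x)=m^{x+\Lambda_\ell}(x),\qquad p(\ell)=\E\,m_\ell(o).$$
For any set $S$ disjoint from $\Lambda'$, we have
\begin{equation}\label{eq-dist}
d(x,S)\ge d\big(x,(\Lambda')^c\big)+d(\Lambda',S)-1\qquad\text{for }x\in\Lambda'.
\end{equation}
Take $S=\Lambda^c$ and apply Lemma~\ref{lem-sandwich} with $k=\pm w^\Lambda$. We find a power of two $r_0$, depending only on $\gamma$, such that
\begin{equation}\label{eq-mono}
m^\Lambda(x)\le m^{\Lambda'}(x)\qquad\text{whenever }x\in\Lambda'\subset\Lambda\text{ and }d(\Lambda',\Lambda^c)\ge r_0 .
\end{equation}
In particular, $m_\ell(x)$ is non-increasing along the powers of two $\ell\ge r_0$.

\subsection{A perturbative analysis}\label{sec-perturb}

In this subsection $N$ is a large power of two and $\Lambda=\Lambda_{5N}$. Let $Z^\pm(h)$ be the partition functions of $\mu^\pm_\Lambda$, and put
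$$G(h)=\tfrac12\log\frac{Z^+(h)}{Z^-(h)},\qquad X=\sum_{x\in\Lambda_N}m^\Lambda(x).$$
For fixed $N$ the function $G$ is bounded, and $\partial G/\partial h_x=m^\Lambda(x)$.

Since the law of the field is non-degenerate, there are compact intervals $I_-,I_+\subset[-M_0,M_0]$ of positive probability with $\max I_-<\min I_+$. In setting (A) we take $M_0=M$.

\begin{lemma}\label{lem-tension}
Suppose that $h'=h$ outside $\Lambda_N$, and that for each $x\in\Lambda_N$ either $h'_x=h_x$ or both values lie in $[-M_0,M_0]$. Then $G(h')-G(h)\le\mathcal T(h)$, where $\mathcal T$ is a function of $h$ alone and
$$\E\,\mathcal T\le CN\,p(N/2)+Ce^{-\gamma N/4}.$$
\end{lemma}
\begin{proof}
Let $Q=\Lambda_{3N}$. Collect in $Y^\pm(\sigma_Q)$ all terms of the exponent of $\mu_\Lambda^\pm$ that involve a site outside $Q$, together with $\pm\sum_{x\in Q}w^\Lambda_x\sigma_x$, exponentiated and summed over the spins in $\Lambda\setminus Q$. Here $\sigma_Q$ is the configuration in $Q$. The function $\psi=\log(Y^+/Y^-)$ is the same for $h$ and $h'$. By \eqref{eq-K} and $w^\Lambda\le w^Q$, it satisfies $\|\partial_y\psi\|\le4w^Q_y$.

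Write $\mu^\pm_h$ for $\mu^\pm_\Lambda$ with field $h$. We have
$$e^{2G(h)}=\mu^-_h(e^{\psi})\qquad\text{and}\qquad e^{-2G(h')}=\mu^+_{h'}(e^{-\psi}).$$
Jensen's inequality therefore gives
\begin{equation}\label{eq-jensen}
2\big(G(h')-G(h)\big)\le\mu^+_{h'}(\psi)-\mu^-_h(\psi).
\end{equation}

Let $v_x=200M_0e^{-\gamma d(x,\Lambda_N)/2}$, and let $\hat\mu^\pm=\mu_\Lambda[\pm(w^\Lambda+v)]$, defined with the field $h$. All four measures $\hat\mu^\pm$, $\mu^+_{h'}$, $\mu^-_h$ are admissible, and $|h'_x-h_x|\le\theta v_x$ for every $x$. We apply Corollary~\ref{cor-compare} with the weights $v$ and $2w^\Lambda+v$. It shows that both $\mu^+_{h'}$ and $\mu^-_h$ lie between $\hat\mu^-$ and $\hat\mu^+$.

The two functions $\sum_{y\in Q}4w^Q_y\sigma_y\pm\psi$ are increasing. Hence any $\nu$ with $\hat\mu^-\preceq\nu\preceq\hat\mu^+$ satisfies
\begin{equation}\label{eq-psi}
|\hat\mu^+(\psi)-\nu(\psi)|\le\sum_{y\in Q}4w_y^Q\big(\hat\mu^+(\sigma_y)-\hat\mu^-(\sigma_y)\big).
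\end{equation}
The sites $y\in\Lambda_{2N}$ contribute at most $CN^2e^{-\gamma N/2}$ to this sum. For $y\in Q\setminus\Lambda_{2N}$, the box $\Lambda'=y+\Lambda_{N/2}$ is at distance at least $N/2$ from both $\Lambda_N$ and $\Lambda^c$. By \eqref{eq-dist}, we then have $w^\Lambda+v\le\frac\theta2w^{\Lambda'}$ on $\Lambda'$ once $N$ is large. Lemma~\ref{lem-sandwich} gives
$$\hat\mu^+(\sigma_y)-\hat\mu^-(\sigma_y)\le2m_{N/2}(y).$$
Combining this with \eqref{eq-jensen} and \eqref{eq-psi}, we may take
$$\mathcal T=C\sum_{y\in Q\setminus\Lambda_{2N}}w^Q_y\,m_{N/2}(y)+Ce^{-\gamma N/4}.$$
Since $\sum_{y\in Q}w_y^Q\le CN$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-tail}
For every $\eta>0$ there is $\delta>0$ such that, for all sufficiently large $N$,
$$\P\Big(X\le\eta\big(N^2p(N/2)+Ne^{-\gamma N/4}\big)\Big)\ge\delta .$$
\end{lemma}
\begin{proof}
Let $P$ be the law of $h_o$, and let $P^\pm=P(\,\cdot\mid I_\pm)$. For $0\le t\le P(I_-)$, let $\P_t$ be the product measure under which $h_x$ has law $P+t(P^+-P^-)$ for $x\in\Lambda_N$ and law $P$ elsewhere. We can couple $h\sim\P$ and $h'\sim\P_t$ by moving some of the values in $\Lambda_N$ from $I_-$ to $I_+$. Lemma~\ref{lem-tension} then gives
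\begin{equation}\label{eq-upper}
\E_tG-\E G\le\E\,\mathcal T .
\end{equation}

For a lower bound, fix all fields except $h_x$. Then $\mu^\pm_\Lambda(\sigma_x)=\tanh(h_x+u^\pm)$, where the $u^\pm$ do not depend on $h_x$ and satisfy $-C\le u^-\le u^+\le C$. Thus
$$m^\Lambda(x)=\frac{\sinh(u^+-u^-)}{2\cosh(h_x+u^+)\cosh(h_x+u^-)}.$$
So the minimum of $m^\Lambda(x)$ over $h_x\in[-M_0,M_0]$ is at least $c$ times its supremum over $h_x\in\mathbb R$. Since $\partial G/\partial h_x=m^\Lambda(x)$ and the intervals $I_\pm$ are separated, we get
$$\frac d{dt}\E_tG=\sum_{x\in\Lambda_N}\E_t\Big[\int G\,P^+(dh_x)-\int G\,P^-(dh_x)\Big]\ge c\,\E_tX .$$

Fix a number $T>0$, integrate this over $0\le t\le T/N$, and use \eqref{eq-upper}. We find $t\le T/N$ with
$$\E_tX\le\frac CT\big(N^2p(N/2)+Ne^{-\gamma N/4}\big).$$
Choose $T=2C/\eta$. By Markov's inequality, the event $\mathcal E$ in the statement has $\P_t(\mathcal E)\ge1/2$. On the other hand,
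$$\E\big[(d\P_t/d\P)^2\big]\le(1+Ct^2)^{|\Lambda_N|}\le e^{CT^2}.$$
This is where the dimension being two is used. By the Cauchy--Schwarz inequality, $\P(\mathcal E)\ge\frac14e^{-CT^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{sec-final}

We first prove that, for some $\alpha\in(0,1/2]$,
\begin{equation}\label{eq-power}
p(L)\le CL^{-\alpha}\qquad\text{for all powers of two }L .
\end{equation}
The value of $\alpha$ is chosen at the end. Until then, all constants are independent of it.

Suppose that \eqref{eq-power} fails. Then there are arbitrarily large powers of two $L$ at which $L^\alpha p(L)$ is at least $1$ and is not exceeded at any smaller power of two. For such an $L$, writing $p=p(L)$, we have
\begin{equation}\label{eq-record}
p\ge L^{-\alpha},\qquad p(r)\le(L/r)^\alpha p\quad\text{for all powers of two }r\le L .
\end{equation}
Put $N=L/8$ and $\ell=N/n$, where $n$ is a power of two to be chosen. With $X$ as in Section~\ref{sec-perturb}, define
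$$\bar X=\frac{X}{|\Lambda_N|\,p},\qquad\bar Y=\frac1{|\Lambda_N|\,p}\sum_{x\in\Lambda_N}m_\ell(x).$$
For large $L$, \eqref{eq-mono} gives $m_L(x)\le m^{\Lambda_{5N}}(x)\le m_\ell(x)$ for all $x\in\Lambda_N$. Together with \eqref{eq-record}, this yields
\begin{equation}\label{eq-means}
\bar X\le\bar Y,\qquad1\le\E\bar X\le\E\bar Y\le(8n)^\alpha .
\end{equation}

By \eqref{eq-record}, $p(N/2)\le4p$, and $e^{-\gamma N/4}\le Np$ for large $L$. Lemma~\ref{lem-tail} with $\eta=1/10$ therefore provides $\delta>0$, independent of $\alpha$, $n$ and $L$, such that
\begin{equation}\label{eq-low}
\P(\bar X\le1/2)\ge\delta .
\end{equation}

Next we show that $\bar Y$ is concentrated. Let $r=|x-y|_\infty$. There are three cases.
\begin{itemize}
\item If $r>2\ell$, then $m_\ell(x)$ and $m_\ell(y)$ are independent.
\item If $4r_0\le r\le2\ell$, choose a power of two $r'\in[r/4,r/2)$. By \eqref{eq-mono}, $m_\ell\le m_{r'}$. The variables $m_{r'}(x)$ and $m_{r'}(y)$ are independent, so $\E[m_\ell(x)m_\ell(y)]\le p(r')^2\le(4L/r)^{2\alpha}p^2$.
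\item If $r<4r_0$, then $\E[m_\ell(x)m_\ell(y)]\le1\le L^{2\alpha}p^2$.
\end{itemize}
Summing over $x,y\in\Lambda_N$ and using $\alpha\le1/2$, we obtain
$$\Var\bar Y\le\frac{C\,L^{2\alpha}\ell^{2-2\alpha}}{N^2}\le\frac Cn .$$

Choose $n$ so large that $\Var\bar Y\le\delta^2/16$. Since $\bar Y\ge\bar X$ and $\E\bar Y\ge1$, \eqref{eq-low} gives
$$\E(\bar Y-\bar X)\ge\E\big[(\bar Y-\tfrac12)\1_{\{\bar X\le1/2\}}\big]\ge\frac\delta2-\sqrt{\Var\bar Y}\ge\frac\delta4 .$$
By \eqref{eq-means}, however, the left side is at most $(8n)^\alpha-1$. Choosing $\alpha$ so small that $(8n)^\alpha-1<\delta/4$ produces a contradiction. This proves \eqref{eq-power}.

Now let $B\subset\Lambda_{N/2}$, where $N$ is any large integer. By Lemma~\ref{lem-sandwich}, $\mu^-_{\Lambda_N}\preceq\mu^\tau_{\Lambda_N}\preceq\mu^+_{\Lambda_N}$ for every $\tau$. Under a monotone coupling of $\mu^\tau_{\Lambda_N}$ and $\mu^+_{\Lambda_N}$, the two spins at $x$ differ with probability at most $m^{\Lambda_N}(x)$. Let $\ell$ be the power of two in $(N/8,N/4]$. By the triangle inequality and \eqref{eq-mono},
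$$\Delta_N(B)\le2\sum_{x\in B}m^{\Lambda_N}(x)\le2\sum_{x\in B}m_\ell(x).$$
Taking expectations and using \eqref{eq-power} gives the stated bound. Small $N$ are covered by enlarging $C$.

Finally, $\Delta_N(B)$ is non-increasing in $N$ by the DLR equations. Hence, almost surely, it tends to zero for every finite $B$. It also bounds the total variation distance on $B$ between any two Gibbs states, so the Gibbs state is unique. \qed

\end{document}
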